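# From basic LP gaps to polynomially many Sherali–Adams levels, with the optimal tradeoff

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ghosh and Tulsiani proved that every integrality gap of the basic LP of a constraint satisfaction problem survives, up to a loss of $\varepsilon$, for $\Omega_\varepsilon(\log N/\log\log N)$ levels of the Sherali–Adams hierarchy on $N$ variables. We improve this to polynomially many levels. For a fixed loss in soundness, the loss in completeness at level $t$ is $O(\log t/\log N)$, simultaneously for all $t\ge\log N$. We also show that this rate is optimal throughout that range, already for Max-Cut. It follows that, for every CSP, improving on a basic LP gap requires linear programs of size $\exp(N^{\Omega(1)})$. The main tool is an inclusion–exclusion formula that cancels long-range correlations exactly while changing a density by at most a constant factor.

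## 1. Introduction

An instance $\Phi$ of a $(k,q)$-CSP has variables with values in $[q]$ and a probability distribution on finitely many constraints. A constraint $C$ has a nonempty scope $S_C$ of at most $k$ variables and a payoff $f_C:[q]^{S_C}\to[0,1]$. Put $\Phi(x)=\mathbb E_C f_C(x|_{S_C})$, and let $\mathrm{OPT}(\Phi)$ and $\mathrm{MIN}(\Phi)$ be its maximum and minimum.

A *copy* of a constraint is obtained by renaming its variables injectively. Taking copies preserves membership in MAX $k$-CSP$(f)$, with or without literals.

The *basic LP* chooses distributions $\mu_v$ on $[q]$ and $\mu_C$ on $[q]^{S_C}$ such that $\mu_C$ has marginal $\mu_v$ at each $v\in S_C$. *Level $t\ge k$ of the Sherali–Adams hierarchy* chooses a distribution $\mathcal D_S$ on $[q]^S$ for every set $S$ of at most $t$ variables. These must be *consistent*: $\mathcal D_T$ is the marginal of $\mathcal D_S$ whenever $T\subseteq S$. Both programs maximize the expected payoff, and we write $\mathrm{LP}(\Phi)$ and $\mathrm{SA}_t(\Phi)$ for their values.

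### Previous results

**All CSPs.** Ghosh and Tulsiani [GT] showed that for every $\Phi_0$ and $\varepsilon>0$ there are $N$-variable instances with
$$\mathrm{OPT}\le\mathrm{OPT}(\Phi_0)+\varepsilon,\qquad \mathrm{SA}_t\ge\mathrm{LP}(\Phi_0)-\varepsilon,\qquad t=\Omega\!\left(\frac{\log N}{\log\log N}\right).$$
To my knowledge this is the best previous bound for all CSPs. Combined with the lifting theorem of Kothari, Meka and Raghavendra [KMR], which strengthens [CLRS], it gives LP size lower bounds of $N^{\Omega(\log N/\log\log N)}$.

**Particular CSPs.** Linear-level gaps are known for predicates that support a balanced pairwise independent distribution [BGMT]. Charikar, Makarychev and Makarychev [CMM] proved $N^{\Omega(1)}$-level gaps for Max-Cut, Unique Games and related problems. Their Max-Cut solution rounds a Euclidean embedding. For $t\ge\log N$ this loses order $\sqrt{\log t/\log N}$ in completeness, which corresponds to $N^{\Omega(\varepsilon^2)}$ levels for a loss of $\varepsilon$.

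**Upper bounds.** For every $\alpha>0$, level $N^\alpha$ beats the basic LP for Max-Cut. O'Donnell and Schramm [OS] showed this for spectral expanders, and Hopkins, Schramm and Trevisan [HST] for all graphs.

### New results

**Theorem 1.** There is an absolute constant $A$ with the following property. Let $k,q\ge2$ and $0<\delta\le1/2$, and put $h=\ln(k\ln q/\delta)$. Let $\Phi_0$ be any instance of a $(k,q)$-CSP. For every sufficiently large $N$ there is an unweighted instance $\Phi$ on $N$ variables, consisting of $O(N\ln q/\delta^2)$ copies of constraints of $\Phi_0$, such that:

(a) every assignment $x$ satisfies $\mathrm{MIN}(\Phi_0)-\delta\le\Phi(x)\le\mathrm{OPT}(\Phi_0)+\delta$;

(b) for every integer $t\ge\ln N$,
$$\mathrm{SA}_t(\Phi)\ \ge\ \Big(1-Ah\,\frac{\ln t}{\ln N}\Big)\,\mathrm{LP}(\Phi_0).$$

In particular, **a $(c,s)$ gap for the basic LP gives a $(c-\varepsilon,s+\delta)$ gap for $N^{\varepsilon/(Ah)}$ levels**. The exponent depends neither on the predicate nor on $\Phi_0$.

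Because (a) is two-sided, the strong approximation resistance gaps of Khot, Tulsiani and Worah [KTW] also extend to polynomially many levels. For Max-Cut, Theorem 1 improves the exponent obtained from [CMM] from order $\varepsilon^2$ to order $\varepsilon$.

The rate $\ln t/\ln N$ cannot be improved, for any choice of instances.

**Theorem 2.** Fix $0<\delta\le1/2$. Let $N$ be sufficiently large and $\ln N\le t\le N$. Every weighted Max-Cut instance on $N$ vertices with $\mathrm{OPT}\le1-\delta$ satisfies
$$\mathrm{SA}_t\ \le\ 1-\frac{\delta^2}{640}\cdot\frac{\ln t}{\ln N}.$$

For fixed $\alpha,\varepsilon>0$ and large $N$, this says that value $1-\varepsilon$ at level $N^\alpha$ implies a cut of value $1-O(\sqrt{\varepsilon/\alpha})$. Whether subexponential LPs have such a guarantee is the first part of Open Problem 2 in [HST].

A relaxation *achieves* $(c,s)$ if its value is at most $c$ on every instance with $\mathrm{OPT}\le s$. General LP relaxations are defined in Section 5.

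**Corollary 3.**

(a) Let $\Phi_0,\delta,h$ be as in Theorem 1, let $\varepsilon>0$, and suppose that
$$\mathrm{OPT}(\Phi_0)+\delta\le s<c\le(1-\varepsilon)\mathrm{LP}(\Phi_0).$$
For large $n$, every LP relaxation that achieves $(c,s)$ on $n$-variable instances made of copies of constraints of $\Phi_0$ has size at least $\exp\big(n^{\Omega(\varepsilon/(h\ln q))}\big)$.

(b) Fix $1/2<s<1$ and $0<\varepsilon<1-s$. For large $n$, the smallest LP relaxation that achieves $(1-\varepsilon,s)$ for Max-Cut has size $\exp(n^{\Theta(\varepsilon)})$. The implied constants depend only on $s$.

The proofs of Theorems 1 and 2 are self-contained. Corollary 3 uses a theorem of [KMR]. I do not claim that the dependence on $k,q,\delta$ is optimal. For $t<\ln N$, the result gives only the loss $O(h\ln\ln N/\ln N)$ inherited from level $\lceil\ln N\rceil$.

### The idea

On a tree, a basic LP solution extends to a distribution whose density is a product $\prod_eK_e$ of edge kernels. After adding noise, the correlation carried by a long path is tiny but not zero. The natural local distributions on a sparse graph are therefore only approximately consistent, and the standard repair costs a factor exponential in $t$.

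We cancel this correlation exactly. On a single path of length $R$, it suffices to subtract from the density one term that carries the end-to-end correlation. In a general subgraph, we use inclusion–exclusion over all paths of length $R$. Each correction is exponentially small in its length. Relative to the product density it costs only the kernels of its two end edges, so the corrected density stays positive.

Several ingredients come from earlier work. The random instance is a variant of those in [KTW, GT]. The use of long paths of degree-two vertices comes from [ABLT, CMM]. Defining local distributions on closures and checking consistency by peeling follows [BGMT, BCK]. The inclusion–exclusion is modelled on the Goulden–Jackson cluster method [GJ].

## 2. An exact local extension theorem

A *network* is a finite simple graph with the following data.

- Each vertex $v$ has a finite probability space $(\Omega_v,\pi_v)$ of full support.
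- Each edge $e=uv$ has a function $K_e(x_u,x_v)$ with $\mathbb E_uK_e=\mathbb E_vK_e=1$.

Here $\mathbb E_U$ averages over independent $x_u\sim\pi_u$, $u\in U$, with the other variables fixed. Put $Q_e=K_e-1$. Kernels are composed by $(F\circ F')(a,b)=\mathbb E_yF(a,y)F'(y,b)$.

A *trail* $\tau=(v_0,\dots,v_\ell)$ is a walk with $|\tau|=\ell\ge1$ distinct edges. Its vertices may repeat, and its two ends may coincide. Put
$$Q_\tau=Q_{v_0v_1}\circ\dots\circ Q_{v_{\ell-1}v_\ell}.$$
This is a function on $\Omega_{v_0}\times\Omega_{v_\ell}$ with mean zero in each argument.

**Theorem 4.** Let $R,t\ge2$ be integers, let $\Lambda\ge1$, and let $\kappa,p\in(0,1)$. Suppose a network $G$ satisfies:

- **(H1)** Its girth is greater than $8R$.
- **(H2)** Every subgraph with $e\le8Rt$ edges has at least $(1-\frac1{6R})e$ vertices.
- **(H3)** Pointwise, $K_e\ge\kappa$ for all edges and $|Q_\tau|\le\Lambda p^{|\tau|}$ for all trails.
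- **(H4)** $2^{17}\Lambda\kappa^{-2}R^6t^3p^R\le1$.

Then there are consistent distributions $\mathcal D_S$ on $\prod_{v\in S}\Omega_v$, for $|S|\le t$, such that for every edge $uv$,
$$\mathcal D_{\{u,v\}}(a,b)=\pi_u(a)\pi_v(b)K_{uv}(a,b).$$

The rest of this section proves Theorem 4. Put $M=8Rt$. Call a network *admissible* if it has at most $M$ edges and satisfies (H1) and (H3). Subgraphs of admissible networks are admissible.

### 2.1 Exact cancellation

A *window* is a path with $R$ edges, considered up to reversal. By (H1), every trail with $R$ edges is a window. A window $P$ is *bare* in $H$ if all its interior vertices have degree two in $H$. Write $\operatorname{int}P$ for the set of interior vertices, and $H\setminus P$ for $H$ with the edges of $P$ deleted.

A *rule* $Y$ assigns to each admissible network $H$ a real function $Y_H$ on $\prod_v\Omega_v$, invariantly under isomorphisms of networks. It is *good* if the following hold.

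- **(G1)** $Y_H=1$ when $H$ has no edges, and $Y$ is multiplicative over disjoint unions.
- **(G2)** If $v$ is a leaf with edge $e$, then $\mathbb E_vY_H=Y_{H\setminus e}$.
- **(G3)** If $P$ is a bare window, then $\mathbb E_{\operatorname{int}P}Y_H=Y_{H\setminus P}$.

The constant rule $Y\equiv1$ is good. We want a positive good rule that equals $K_e$ on a single edge $e$. We obtain it as a fixed point of an operator $\mathcal T$ on rules, which we now define.

**Strands.** A *joint at $v$* is an unordered pair of distinct edges at $v$. A set $J$ of joints is a *linkage* if, at each vertex, its joints are pairwise disjoint. Following the joints of a linkage partitions the edges of $H$ into *strands*. A strand is one of the following:

- an *open strand*, which is a trail considered up to reversal, possibly a single edge;
- a *circuit*, which is a closed trail considered up to rotation and reversal, with a joint at every position.

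An open strand may start and end at the same vertex, but it has no joint between its first and last edge there.

**Weights.** For an open strand $\tau=(v_0,\dots,v_\ell)$, put $\bar Q_\tau=Q_\tau(x_{v_0},x_{v_\ell})$. Let $\tau^\circ$ be the path network on distinct copies of $v_1,\dots,v_{\ell-1}$, with the inherited spaces and kernels. It is empty if $\ell=1$.

For a circuit, put $\bar Q_\tau=\mathbb E_yQ_\tau(y,y)$, which does not depend on the starting point. Let $\tau^\circ$ be the cycle network on distinct copies of all its positions.

In both cases $\tau^\circ$ is admissible, since its trails are copies of trails of $H$ and every circuit has more than $8R$ edges. We regard $Y_{\tau^\circ}$ as a function on assignments to $H$ by giving each copy of $v$ the value $x_v$. Define
$$w(\tau)=\begin{cases}K_e&\text{if $\tau$ is a single edge }e,\\ \bar Q_\tau\,Y_{\tau^\circ}&\text{otherwise,}\end{cases}
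\qquad w_H(J)=\prod_{\tau\text{ a strand of }J}w(\tau).$$

**The operator.** For a set $\mathcal W$ of windows, let $J(\mathcal W)$ be the set of joints formed by consecutive edges of its members. Call $\mathcal W$ *compatible* if $J(\mathcal W)$ is a linkage. Define
$$(\mathcal TY)_H=\sum_{\mathcal W\text{ compatible in }H}(-1)^{|\mathcal W|}\,w_H(J(\mathcal W)).\tag{1}$$
The term $\mathcal W=\emptyset$ is the product density $B_H:=\prod_{e\in H}K_e$.

For example, if $R=2$ and $H$ is a path with edges $e,f$, then (1) equals $K_eK_f-Q_e\circ Q_f$. Its average over the middle vertex is exactly $1$.

**Lemma 5.** If $Y$ is good, then $\mathcal TY$ is good.

*Proof.* Property (G1) is immediate from (1).

For (G2), let $v$ be a leaf with edge $e$. If a window of $\mathcal W$ uses $e$, then $v$ is an end of an open strand $\tau$ with more than one edge. The variable $x_v$ then occurs only as one argument of $Q_\tau$, so the term averages to zero. The remaining sets $\mathcal W$ are exactly the compatible sets in $H\setminus e$. For them, $x_v$ occurs only in the factor $K_e$, which averages to $1$.

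For (G3), let $P$ be a bare window. Its joints are at vertices of degree two, so they conflict with no other joint. Adding or removing $P$ therefore preserves compatibility. Pair each compatible $\mathcal W\not\ni P$ with $\mathcal W\cup\{P\}$, and let $J\subseteq J'$ be their linkages. We claim that
$$\mathbb E_{\operatorname{int}P}\big[w_H(J)-w_H(J')\big]=
\begin{cases}w_{H\setminus P}(J)&\text{if no joint of $J$ uses an edge of }P,\\0&\text{otherwise.}\end{cases}\tag{2}$$
The first case occurs exactly when $\mathcal W$ is a compatible set in $H\setminus P$. So multiplying (2) by $(-1)^{|\mathcal W|}$ and summing gives (G3).

Equation (2) is trivial if $J=J'$. Otherwise let $U\subseteq\operatorname{int}P$ be the nonempty set of vertices at which $J'$ has a joint and $J$ does not. Let $\tau$ be the strand of $J'$ that contains $P$. In $J$, this strand is cut at $U$ into open *pieces*, each containing an edge of $P$. All other strands are common to $J$ and $J'$ and avoid $\operatorname{int}P$, so their weights factor out.

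Write the weight of each piece $\sigma$ as an *outer kernel* times the *inner factor* $Y_{\sigma^\circ}$. The outer kernel is $1+Q_\sigma$ if $\sigma$ is a single edge and $Q_\sigma$ otherwise. Variables in $U$ occur only in outer kernels. Variables in $\operatorname{int}P\setminus U$ occur only in inner factors. We can therefore average the two products separately.

*Outer kernels.* Averaging over $U$ composes the outer kernels along $\tau$, and takes the trace if $\tau$ is a circuit. The composition of the constant kernel $1$ with any $Q_\sigma$, in either order, is zero. Hence the result is $\bar Q_\tau$, unless every piece is a single edge. That exception is exactly the first case of (2). In that case $\tau=P$ and the result is $1+\bar Q_\tau$.

*Inner factors.* Each vertex of $\operatorname{int}P$ has exactly one copy in $\tau^\circ$, with which we identify it. The disjoint union of the networks $\sigma^\circ$ is $\tau^\circ-U$, obtained from $\tau^\circ$ by deleting the vertices of $U$. By (G1), the product of the inner factors is $Y_{\tau^\circ-U}$. Since $U\ne\emptyset$, the edges of $P$ that remain in $\tau^\circ-U$ can be removed one at a time at leaves lying in $\operatorname{int}P$. So (G2) gives
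$$\mathbb E_{\operatorname{int}P}Y_{\tau^\circ-U}=Y_{\tau^\circ\setminus P}.$$

*The uncut strand.* Its weight is $\bar Q_\tau Y_{\tau^\circ}$, and $\bar Q_\tau$ does not involve $\operatorname{int}P$. We again have
$$\mathbb E_{\operatorname{int}P}Y_{\tau^\circ}=Y_{\tau^\circ\setminus P}.$$
If $\tau^\circ$ contains all of $P$, this is (G3) for $Y$. Otherwise $P$ is an initial or final segment of the open strand $\tau$, and it follows from (G2).

The two averaged weights thus cancel, except in the first case of (2). There they differ by $Y_{\tau^\circ\setminus P}=1$, and the remaining strands contribute $w_{H\setminus P}(J)$. This proves (2). ∎

### 2.2 Positivity

**Lemma 6.** There is a good rule $Z$ with $Z_H>0$ for every admissible $H$, and with $Z_e=K_e$ on a single edge.

*Proof.* **Collecting terms.** A set $\mathcal W$ with $J(\mathcal W)=J$ is obtained by choosing, independently along each strand of $J$, a set of windows that covers all joints of that strand. Therefore
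$$(\mathcal TY)_H=\sum_{J}\ \prod_{\tau\text{ a strand of }J}\chi(\tau)\,w(\tau),\tag{3}$$
where $\chi(\tau)$ is the sum of $(-1)^{\text{number of windows}}$ over these choices. We have $\chi(\tau)=1$ for a single edge, and $\chi(\tau)=0$ for $1<|\tau|<R$. Call $\tau$ *long* if $|\tau|\ge R$.

Let $a_n$ be the sum of $(-1)^{\text{number of parts}}$ over the compositions of $n$ with parts in $\{1,\dots,R-1\}$. Then
$$\sum_na_nz^n=\frac1{1+z+\dots+z^{R-1}}=\frac{1-z}{1-z^R},$$
so $|a_n|\le1$.

On an open strand of length $\ell\ge R$, the starting positions of the windows must run from $0$ to $\ell-R$ with gaps at most $R-1$. Thus $\chi(\tau)=-a_{\ell-R}$. On a circuit of length $\ell$, all cyclic gaps must be at most $R-1$. The gap containing a fixed edge has some length $g$ and $g$ possible positions, so $\chi(\tau)=-\sum_{g=1}^{R-1}g\,a_{\ell-g}$. In both cases $|\chi(\tau)|\le R^2$.

**Counting strands.** An admissible $H$ has at most $2M$ non-isolated vertices. By (H1), a trail with at most $R$ edges is determined by its ends. Hence a trail of length $\ell\in[jR,(j+1)R)$, with $j\ge1$, is determined by $\ell$ and at most $j+2\le3j$ of its vertices. Each trail gives at most one open strand and one circuit. Summing over all possible long strands in $H$,
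$$\sum_{\tau\text{ long}}p^{|\tau|}\le2R\sum_{j\ge1}(8M^3p^R)^j\le32RM^3p^R,$$
since $8M^3p^R\le1/2$ by (H4). Using (H4) again,
$$\sum_{\tau\text{ long}}R^2\Lambda\kappa^{-2}p^{|\tau|}\le\frac18.\tag{4}$$

**A fixed point.** Let $Y^0\equiv1$ and $Y^{n+1}=\mathcal TY^n$. All these rules are good, by Lemma 5.

On a path, $\mathcal TY$ depends only on the values of $Y$ on shorter paths. So $Y^n$ is eventually constant on each path.

On a cycle $H$, the only circuit is $H$ itself. So (3) reads
$$Y^{n+1}_H=F_n+\theta Y^n_H,\qquad\theta=\chi(H)\bar Q_H,$$
where $F_n$ depends only on values of $Y^n$ on paths. Thus $F_n$ is eventually equal to a fixed function $F$. By (4), $|\theta|\le1/8$, so $Y^n_H$ converges to $F/(1-\theta)$.

For general $H$, expression (3) is a polynomial in values of $Y$ on paths and cycles. Hence $Y^n$ converges on every admissible network. The limit $Z$ is good and satisfies $Z=\mathcal TZ$. In particular $Z_e=K_e$.

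**The bound.** If a long strand satisfies $|Z_{\tau^\circ}|\le2B_{\tau^\circ}$, then
$$\frac{|\chi(\tau)w(\tau)|}{\prod_{e\in\tau}K_e}\le2R^2\Lambda\kappa^{-2}p^{|\tau|},$$
because $\tau^\circ$ omits at most two edges of $\tau$. A nonzero term of (3) is determined by its set of long strands. So if all long strands of $H$ satisfy this hypothesis, then (4) gives
$$\Big|\frac{Z_H}{B_H}-1\Big|\le\prod_{\tau\text{ long}}\big(1+2R^2\Lambda\kappa^{-2}p^{|\tau|}\big)-1\le e^{1/4}-1<0.3.\tag{5}$$

By induction on length, (5) holds on all paths. On a cycle $H$, the same estimate gives $|F|\le1.3B_H$, and so $|Z_H|\le\frac87\cdot1.3B_H\le2B_H$. The hypothesis therefore holds for every long strand, and (5) holds for every admissible $H$. Since $B_H>0$, we get $Z_H>0$. ∎

### 2.3 Closures and the proof of Theorem 4

Identify subgraphs of $G$ with their edge sets, so that they have no isolated vertices. Let $|S|\le t$. An *$S$-move* on a subgraph deletes either the edge at a leaf outside $S$, or a bare window whose interior avoids $S$. A subgraph is *$S$-reduced* if it admits no $S$-move.

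We use the following observation.

> $(\ast)$ If $F\subseteq H$ and $F$ is $S$-reduced, then an $S$-move on $H$ deletes no edge of $F$.

For a leaf move this is clear. Suppose $F$ contained an edge of the deleted window. Since $F$ has no leaf outside $S$, it would contain the whole window. That window would be bare in $F$, a contradiction.

**Lemma 7.** An $S$-reduced subgraph with $e\le M$ edges has $e\le4R|S|$.

*Proof.* Let it have $v$ vertices. Let $X$ be the set of its vertices that lie in $S$ or have degree at least three. All other vertices have degree two. By (H2),
$$\sum_{x\in X}(\deg x-2)=2(e-v)\le\frac e{3R}.$$
We have $\deg x\le3(\deg x-2)$ for $x\in X\setminus S$, and $\deg x\le3(\deg x-2)+4$ for $x\in X\cap S$. Hence $\sum_{x\in X}\deg x\le e/R+4|S|$.

No component is a cycle avoiding $X$, since by (H1) it would admit a move. So the edges split into $\frac12\sum_{x\in X}\deg x$ trails whose ends are in $X$ and whose interior vertices are not. Each has fewer than $R$ edges, since otherwise it admits a move. Thus $e\le e/2+2R|S|$. ∎

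By $(\ast)$, the union of two $S$-reduced subgraphs is $S$-reduced. If each has at most $M$ edges, then each has at most $M/2$ edges by Lemma 7, so their union has at most $M$. There is therefore a unique largest $S$-reduced subgraph with at most $M$ edges. Call it $\operatorname{cl}(S)$, and define
$$\mathcal D_S(a)=\mathbb E\big[Z_{\operatorname{cl}(S)}(x)\,\mathbf 1\{x_S=a\}\big],$$
where the expectation is over $x\sim\prod_v\pi_v$. This is nonnegative by Lemma 6.

Let $T\subseteq S$. A $T$-reduced subgraph is also $S$-reduced, so $\operatorname{cl}(T)\subseteq\operatorname{cl}(S)$. Apply $T$-moves to $\operatorname{cl}(S)$ until none is possible. The result is $T$-reduced and, by $(\ast)$, contains $\operatorname{cl}(T)$. So it equals $\operatorname{cl}(T)$. By (G2) and (G3), no move changes $\mathbb E[Z_H\mathbf 1\{x_T=a\}]$. Hence $\mathcal D_T$ is the marginal of $\mathcal D_S$. Since $\operatorname{cl}(\emptyset)$ is empty by Lemma 7, every $\mathcal D_S$ has total mass $1$.

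Finally, let $S=\{u,v\}$ be an edge. This edge is $S$-reduced, so it lies in $\operatorname{cl}(S)$. By Lemma 7, $\operatorname{cl}(S)$ has at most $8R$ edges, so by (H1) it is a forest. Its leaves lie in $\{u,v\}$, so it is just the edge $uv$. Thus $\mathcal D_{\{u,v\}}=\pi_u\pi_vK_{uv}$. This proves Theorem 4. ∎

## 3. Proof of Theorem 1

### 3.1 The instance

Let $\Phi_0$ have variables $1,\dots,n_0$, and fix an optimal basic LP solution $\mu$. Put
$$d=\Big\lceil\frac{4\ln q}{\delta^2}\Big\rceil,\qquad m=dN,\qquad\Delta=3kd,\qquad R=\Big\lfloor\frac{\ln N}{32\ln(4\Delta)}\Big\rfloor.$$
Then $\ln(4\Delta)=O(h)$ and $(4\Delta)^{8R}\le N^{1/4}$.

Let $p_i=\Pr_{C\sim\Phi_0}[i\in S_C]$, so that $\sum_ip_i\le k$. For large $N$ we can partition $N$ new variables into sets $X_1,\dots,X_{n_0}$ with
$$|X_i|\ge\frac N3\Big(\frac{p_i}k+\frac1{n_0}\Big).$$

Generate $m$ constraints independently as follows. Sample a constraint of $\Phi_0$, and replace each of its variables $i$ by an independent uniform element of $X_i$. Each new variable $v$ and each new constraint $C$ inherits a distribution $\mu_v$ or $\mu_C$ from its original. These form a basic LP solution.

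**Values.** Fix an assignment $x$. The expected payoff of a new constraint is $\mathbb E\,\Phi_0(\xi)$, where $\xi_i$ is the value of $x$ at an independent uniform element of $X_i$. This lies between $\mathrm{MIN}(\Phi_0)$ and $\mathrm{OPT}(\Phi_0)$. By Hoeffding's inequality, the average payoff deviates from its expectation by more than $\delta/2$ with probability at most $2e^{-m\delta^2/2}\le2q^{-2N}$. So with probability $1-o(1)$, statement (a) holds for all $x$, with $\delta/2$ in place of $\delta$.

Similarly, with probability $1-o(1)$ the inherited LP solution has value at least $\mathrm{LP}(\Phi_0)-N^{-1/3}$.

**Subgraph counts.** Consider the bipartite incidence graph of variables and constraints, and put $b=3n_0$. For a new constraint $C$, a set of variables $W$, and a variable $u\notin W$,
$$\Pr[u\in S_C]\le\frac{3k}N,\qquad\Pr[W\cup\{u\}\subseteq S_C]\le\frac bN\Pr[W\subseteq S_C].\tag{6}$$
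The first inequality holds because $p_i/|X_i|\le3k/N$. For the second, condition on the original constraint and use $|X_i|\ge N/b$.

Let $F$ be a connected bipartite graph with $v$ vertices and $v-1+j$ edges, rooted at a vertex that is to be mapped to a constraint. We claim that the expected number of injective embeddings of $F$ is at most
$$m\,\Delta^{v-1}(b/N)^j.\tag{7}$$

Fix a spanning tree of $F$. By (6) and the independence of the constraints, each of the $j$ other edges contributes a factor of at most $b/N$. Now build the tree from its root, which has $m$ possible images. A new variable vertex has at most $k\le\Delta$ possible images. A new constraint vertex must be mapped to a constraint not yet used, so it contributes a factor of at most $m\cdot3k/N=\Delta$ in expectation. This proves (7).

**Short cycles.** By (7), the expected number of cycles of length at most $8R$ is at most $8Rdb\,N^{1/4}$. With probability $1-o(1)$ there are at most $N^{1/3}$ of them.

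**Sparsity.** Put $\eta=1/(6R)$. Suppose some subgraph with $e\le N^{1/10}$ edges has $v<(1-\eta)e$ vertices. Passing to a component, we may assume it is connected. Since $e-v>\eta v$, it contains a spanning tree together with $j=\lfloor\eta v\rfloor+2$ further edges.

There are at most $4^vv^{2j}$ rooted graphs of this form. For large $N$,
$$(4\Delta)^v\le(4\Delta)^{6R(j-1)}\le N^{(j-1)/4},\qquad bv^2/N\le N^{-3/4}.$$
By (7), the expected number of such subgraphs with a given $v$ is at most
$$dN\cdot N^{(j-1)/4}\cdot N^{-3j/4}\le dN^{-1/4}.$$
The sum over $v\le N^{1/10}$ is $o(1)$. So with probability $1-o(1)$ no such subgraph exists.

Fix an outcome with all these properties. Delete one constraint from every cycle of length at most $8R$. This changes any average of $[0,1]$-valued quantities over the constraints by at most $N^{-2/3}$. Call the resulting instance $\Phi$ and its incidence graph $G$. For large $N$:

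- $\Phi$ satisfies (a).
- The inherited LP solution has value at least $\mathrm{LP}(\Phi_0)-N^{-1/4}$.
- $G$ satisfies (H1), and it satisfies (H2) whenever $8Rt\le N^{1/10}$.

### 3.2 The Sherali–Adams solution

Let $t\ge\ln N$ and put $\varepsilon=24\ln t/R$. We show that
$$\mathrm{SA}_t(\Phi)\ge(1-3\varepsilon)\,\mathrm{LP}(\Phi_0).$$
This gives (b), because $1/R=O(h/\ln N)$. We may assume $\varepsilon\le1/2$ and $\mathrm{LP}(\Phi_0)>0$. Then $t\le N^{1/48}$, so (H2) holds for large $N$.

**The network.** For a variable $v$, let $\Omega_v$ be the support of $\mu_v$, and let $\pi_v=\mu_v$. For a constraint $C$, let
$$\Omega_C=\prod_{v\in S_C}\Omega_v,\qquad\pi_C=(1-\varepsilon)\mu_C+\varepsilon\prod_{v\in S_C}\mu_v.$$
The one-variable marginals of $\pi_C$ are the $\pi_v$. Put $\kappa=\varepsilon/k$, and for $v\in S_C$ define
$$I_{Cv}(\alpha,a)=\frac{\mathbf 1\{\alpha_v=a\}}{\pi_v(a)},\qquad K_{Cv}=\kappa+(1-\kappa)I_{Cv}.$$
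This makes $G$ a network with $K_e\ge\kappa$ and $Q_{Cv}=(1-\kappa)(I_{Cv}-1)$.

**Checking (H3).** For distinct $u,v\in S_C$, direct calculation gives
$$Q_{uC}\circ Q_{Cv}=(1-\kappa)^2(1-\varepsilon)(I_{uCv}-1),\qquad I_{uCv}(a,a')=\frac{\mu_C(\alpha_u=a,\ \alpha_v=a')}{\pi_u(a)\pi_v(a')}.$$

Let $\Lambda_0$ be the maximum of $1/\pi_v(a)$ over variables $v$ and $a\in\Omega_v$. It depends only on the LP solution for $\Phi_0$. The kernels $I_{Cv}$ and $I_{uCv}$ take values in $[0,\Lambda_0]$ and have mean one in each argument. Composition preserves both properties. Such kernels also satisfy $(I-1)\circ(I'-1)=I\circ I'-1$.

A trail $\tau$ of length $\ell$ has at least $(\ell-2)/2$ interior positions at constraints. At each of them, it enters and leaves through distinct variables. Hence
$$|Q_\tau|\le\Lambda_0(1-\varepsilon)^{(\ell-2)/2}\le2\Lambda_0\,p^\ell,\qquad p=\sqrt{1-\varepsilon}.$$
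So (H3) holds with $\Lambda=2\Lambda_0$.

**Checking (H4).** We have $p^R\le e^{-\varepsilon R/2}=t^{-12}$ and $1/\varepsilon\le R\le t$. The left side of (H4) is therefore at most
$$2^{18}\Lambda_0k^2\,t^{2+6+3-12}\le\frac{2^{18}\Lambda_0k^2}{\ln N}.$$
This is at most $1$ for large $N$, uniformly in $t$.

**The value.** Theorem 4 now gives consistent distributions on all sets of at most $t$ vertices of $G$. Those on sets of variables form a level-$t$ solution for $\Phi$.

Fix a constraint $C$. Since $t\ge k+1$ for large $N$, we can sample $(\alpha,x)$ from $\mathcal D_{\{C\}\cup S_C}$. By the prescribed edge marginals, $\alpha\sim\pi_C$, and $\Pr[x_v\ne\alpha_v\mid\alpha]\le\kappa$ for each $v\in S_C$. A union bound gives $\Pr[x=\alpha\mid\alpha]\ge1-\varepsilon$. Since payoffs are nonnegative,
$$\mathbb E f_C(x)\ge(1-\varepsilon)\,\mathbb E_{\pi_C}f_C\ge(1-\varepsilon)^2\,\mathbb E_{\mu_C}f_C.$$
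Averaging over $C$ and using $\varepsilon\ge1/\ln N$, we obtain for large $N$
$$\mathrm{SA}_t(\Phi)\ge(1-2\varepsilon)\big(\mathrm{LP}(\Phi_0)-N^{-1/4}\big)\ge(1-3\varepsilon)\,\mathrm{LP}(\Phi_0).$$
This proves Theorem 1. ∎

## 4. Proof of Theorem 2

We combine Trevisan's recursive spectral partitioning [Tre] with a version of the random-walk argument of [OS, HST].

Normalize the edge weights $w_{uv}$ to sum to $1$. Consider an induced subgraph $H$ of positive total weight $r(H)$. Discard its isolated vertices, let $d_v$ be the weighted degrees in $H$, and put
$$\gamma(H)=\min_{f\ne0}\frac{\sum_{uv\in H}w_{uv}(f_u+f_v)^2}{2\sum_vd_vf_v^2}\in[0,1].$$

### Step 1: some induced subgraph has $r(H)\gamma(H)\ge\delta^2/64$

This step is Trevisan's argument. Take a minimizer $f$ for $H$, scaled so that $\max_v|f_v|=1$. For uniform $\theta\in(0,1]$, put $y_v=\operatorname{sign}(f_v)\mathbf 1\{f_v^2\ge\theta\}$. Then
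$$\mathbb E|y_v|=f_v^2,\qquad\mathbb E|y_u+y_v|\le|f_u+f_v|\,(|f_u|+|f_v|).$$
By Cauchy–Schwarz and averaging, some nonzero $y\in\{-1,0,1\}^{V(H)}$ satisfies
$$\sum_{uv\in H}w_{uv}|y_u+y_v|\le2\sqrt{\gamma(H)}\,\sum_vd_v|y_v|.$$

Start with the whole graph. Assign the vertices in the support of $y$ according to their signs, delete them, and repeat until no edge of positive weight remains. Let $r_i,\gamma_i$ be the parameters at step $i$.

An edge deleted at step $i$ is certainly cut unless $|y_u+y_v|\ge1$. Since $\sum_vd_v|y_v|\le2(r_i-r_{i+1})$, the edges lost at this step weigh at most $4\sqrt{\gamma_i}\,(r_i-r_{i+1})$. With $a=\max_ir_i\gamma_i$, the hypothesis $\mathrm{OPT}\le1-\delta$ gives
$$\delta\le4\sqrt a\,\sum_i\frac{r_i-r_{i+1}}{\sqrt{r_i}}\le8\sqrt a.$$

Fix $H$ with $r\gamma\ge\delta^2/64$. In particular $\gamma\ge\delta^2/64$.

### Step 2: every level-$t$ solution loses a fraction $\gamma\ln t/(10\ln N)$ of the weight of $H$

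Use values $\pm1$, and let $X_{uv}$ be the local expectation of $x_ux_v$. Let $\mathsf P$ be the random walk matrix of $H$, with stationary distribution $\pi$. The matrix $\mathsf M=(I-\mathsf P)/2$ is self-adjoint on $L^2(\pi)$, and its spectrum lies in $[0,1-\gamma]$. Define
$$\rho_\ell=\sum_{u,v}\pi_u\,\mathsf M^\ell(u,v)\,X_{uv}.$$
Then $\rho_1\in[0,1]$ is the normalized value of the solution on $H$.

Let $\widetilde{\mathsf M}$ be the symmetric matrix with entries $\sqrt{\pi_u/\pi_v}\,\mathsf M(u,v)$. Since $|X_{uv}|\le1$, Cauchy–Schwarz gives
$$|\rho_\ell|\le\sum_{u,v}\sqrt{\pi_u\pi_v}\,|\widetilde{\mathsf M}^\ell(u,v)|\le\|\widetilde{\mathsf M}^\ell\|_F\le\sqrt N\,e^{-\gamma\ell}.\tag{8}$$

The matrix $\mathsf M$ describes a signed walk. With probability $1/2$ it stays put, and otherwise it takes a step and flips its sign. Sample $u\sim\pi$ and $t-1$ independent walks of length $\ell$ from $u$. Let their endpoints be $v_i$ and their signs $\sigma_i$. Then sample $x$ from the local distribution on $\{u,v_1,\dots,v_{t-1}\}$, and put $\bar x=\frac1{t-1}\sum_i\sigma_ix_{v_i}$.

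We have $\rho_\ell=\mathbb E[x_u\bar x]$. By Cauchy–Schwarz and reversibility,
$$\rho_\ell^2\le\mathbb E\,\bar x^2=\frac1{t-1}+\frac{t-2}{t-1}\,\rho_{2\ell}.$$
(Kothari and Lin [KL] give a general form of this sampling inequality.)

Put $\beta=(t-2)^{-1/2}$ and $z=\rho_\ell^2\le1$. If $z\ge\beta$, then
$$\rho_{2\ell}\ge z-\beta^2(1-z)\ge z\,(1-\beta+\beta z)\ge z^{1+\beta},\tag{9}$$
where the last step is the weighted AM–GM inequality.

Choose $L=2^j$ with $\ln N/\gamma\le L<2\ln N/\gamma$. Then $j=O_\delta(\ln\ln N)$ and $\beta=O((\ln N)^{-1/2})$. So $(1+\beta)^j\le2$ for large $N$.

Suppose $\rho_1^{2L}\ge\beta$. Induction on $i\le j$, using (9), gives
$$\rho_{2^i}\ge\rho_1^{2^i(1+\beta)^i}\ge\rho_1^{2^{i+1}}.$$
The hypothesis of (9) holds at each step $i<j$, because $\rho_{2^i}^2\ge\rho_1^{2^{i+2}}\ge\rho_1^{2L}\ge\beta$. Thus $\rho_L\ge\beta>N^{-1/2}$, which contradicts (8).

Therefore, for large $N$,
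$$\rho_1<\beta^{1/(2L)}\le\exp\Big(-\frac{\gamma\ln(t-2)}{8\ln N}\Big)\le1-\frac{\gamma\ln t}{10\ln N}.$$
The loss on the whole graph is at least $r(1-\rho_1)\ge\delta^2\ln t/(640\ln N)$. ∎

## 5. General linear programs

Following [CLRS, KMR], an *LP relaxation of size $r$* for a class of $n$-variable instances consists of the following:

- vectors $v_x$ for assignments and $w_\Phi$ for instances, with $\langle w_\Phi,v_x\rangle=\Phi(x)$;
- a polytope defined by $r$ inequalities that contains every $v_x$.

Its value on $\Phi$ is the maximum of $\langle w_\Phi,\cdot\rangle$ over the polytope. Suppose it achieves $(c,s)$. By Farkas' lemma, the matrix $(c-\Phi(x))$, indexed by instances with $\mathrm{OPT}(\Phi)\le s$ and by assignments, then has nonnegative rank at most $r+1$.

For $F:\{\pm1\}^{m}\to\mathbb R_{\ge0}$, let $\deg_+F$ be the least $t$ such that $F$ is a sum of nonnegative functions of at most $t$ coordinates each.

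**Theorem (Kothari–Meka–Raghavendra [KMR, Section 1.2]).** There are constants $c_0,C_0>0$ and functions $g_b:\{0,1\}^b\times\{0,1\}^b\to\{\pm1\}$ with the following property. Let $F:\{\pm1\}^m\to\mathbb R_{\ge0}$ have mean $1$, let $\eta\ge1/m$, and let $b\ge C_0\log m$. Then the matrix $\big(F(g_b(x_1,y_1),\dots,g_b(x_m,y_m))\big)_{x,y}$ has nonnegative rank at least
$$2^{c_0b(\deg_+(F+\eta)-8\deg F)}.$$

**Proof of Corollary 3(a).** Take $\Phi$ on $N$ variables from Theorem 1, and let $t=\lfloor N^{\varepsilon/(2Ah)}\rfloor$. For large $N$,
$$\mathrm{OPT}(\Phi)\le s,\qquad\mathrm{SA}_t(\Phi)\ge(1-\varepsilon/2)\,\mathrm{LP}(\Phi_0)>c+1/N.$$

Put $\ell=\lceil\log_2q\rceil$ and fix a surjection $\varphi:\{\pm1\}^\ell\to[q]$. Define a function of $\ell N$ bits by
$$F(z)=\frac{c-\Phi(\varphi(z_1),\dots,\varphi(z_N))}{a},$$
where $a\in(0,1]$ is chosen to make the mean $1$. Then $F\ge0$ and $\deg F\le k\ell$.

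We claim that $\deg_+(F+1/N)>t$. Otherwise, substituting a right inverse of $\varphi$ expresses $c+a/N-\Phi$ as a sum of nonnegative functions of at most $t$ variables. A level-$t$ solution defines a linear functional on the span of such functions, and this functional is nonnegative on each of them. That would give $\mathrm{SA}_t(\Phi)\le c+1/N$, a contradiction.

Take $b=\lceil C_0\log(\ell N)\rceil$. Introduce a variable $(i,y')$ for every $i\in[N]$ and $y'\in(\{0,1\}^b)^\ell$. There are $N2^{b\ell}=N^{O(\ell)}$ of them. For $x,y\in((\{0,1\}^b)^\ell)^N$, let $\Phi^y$ be the copy of $\Phi$ on the variables $(i,y_i)$. Let $\sigma^x$ be the assignment
$$\sigma^x(i,y')=\varphi\big(g_b(x_{i1},y'_1),\dots,g_b(x_{i\ell},y'_\ell)\big).$$

Then $\mathrm{OPT}(\Phi^y)\le s$, and the matrix $(c-\Phi^y(\sigma^x))_{x,y}$ is $a$ times the matrix in the theorem. Its nonnegative rank is therefore $2^{\Omega(t)}$.

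Given $n$, choose the largest $N$ with $N2^{b\ell}\le n$ and pad with unused variables. Then $N=n^{\Omega(1/\ln q)}$, so $t=n^{\Omega(\varepsilon/(h\ln q))}$. ∎

**Proof of Corollary 3(b).** A complete graph has basic LP value $1$, and its maximum cut tends to $1/2$ as it grows. Part (a), with $\delta=(s-1/2)/2$, gives the lower bound.

For the upper bound, use level $t=\min\{n,\lceil n^{640\varepsilon/(1-s)^2}\rceil\}$. If $t=n$, the relaxation is exact. Otherwise it achieves $(1-\varepsilon,s)$ by Theorem 2. Its size is $n^{O(t)}=\exp(n^{O(\varepsilon)})$. ∎
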